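# Near-Optimal $H_\infty$ Model Reduction From Block Hankel Embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the non-convex problem of approximating a stable linear system by one of order $k$ in the $H_\infty$ norm. Existing polynomial-time methods guarantee an error within a factor $O(k)$ of the optimum. We show that the exact problem is NP-hard, already for $k=1$, and that a polynomial-time algorithm comes within a factor $1+\varepsilon$ of the optimal order-$k$ error using $O(k/\varepsilon)$ states. The same algorithm has ratio $O(\delta^{-1/2})$ with $\lceil(1+\delta)k\rceil$ states, $\delta\le1$, and ratio $O(\sqrt k)$ with $k$ states. It embeds the system into a block Hankel matrix, solves a reweighted convex problem there, and rounds the solution. The rounding rests on a new a priori estimate: $j$ additional states divide the classical sum of neglected Hankel singular values by a multiple of $j$. No constant depends on the number of states, inputs or outputs.

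## I. Introduction

Models of circuits, flexible structures and diffusion processes often have far more states than can be used in simulation or feedback design. They are therefore replaced by smaller models. Robust control measures the resulting error by its worst-case energy gain, the $H_\infty$ norm.

We consider systems
$$x_{t+1}=\mathbf Ax_t+\mathbf Bu_t,\qquad y_t=\mathbf Cx_t+\mathbf Du_t,$$
with $x_t\in\mathbb R^n$, $u_t\in\mathbb R^m$ and $y_t\in\mathbb R^p$. The spectral radius of $\mathbf A$ is at most $1-1/T$ for some $T\ge2$. The transfer function and its norm are
$$G(z)=\sum_{t\ge0}G_tz^t=\mathbf D+\sum_{t\ge1}\mathbf C\mathbf A^{t-1}\mathbf B\,z^t,\qquad \|G\|_\infty=\max_{|z|=1}\|G(z)\|.$$
Continuous-time systems reduce to this case by the bilinear transform.

### A. Optimal $H_\infty$ Model Reduction

**Problem I.1.** Given $G$ and $k$, find a stable system $F$ of order at most $k$ whose error attains or approximates
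$$\gamma_k(G):=\inf\{\|G-F\|_\infty:\ F\text{ stable},\ \operatorname{ord}F\le k\}.$$

Antoulas and Astolfi [1] include best $H_\infty$ approximation among the unsolved problems of systems theory. The standard estimates, due to Glover [2], involve the Hankel singular values $\sigma_1(G)\ge\sigma_2(G)\ge\dots$:
$$\sigma_{k+1}(G)\le\gamma_k(G)\le\sum_{i>k}\sigma_i(G).\tag{1}$$
The two sides can differ by a factor $n-k$. This leaves two questions:

- How closely can an efficient algorithm approach $\gamma_k(G)$?
- Can the upper bound in (1) be improved, uniformly in the number of inputs and outputs?

### B. Our Contribution

Our starting point is the approach of Kümmerle, Maggioni and Tang [3] to recovering a matrix from samples of its powers. They trade the nonlinear relation between the powers for the low rank of a block Hankel matrix. They then minimize convex surrogates whose weights distinguish the tangent space of the low-rank manifold from its complement.

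We use this idea for approximation instead of exact recovery. One reweighting step produces a system that is close to $G$ and has a small tail of Hankel singular values. A rounding theorem then converts it into a system of low order.

**Theorem I.1** (informal version). *Computing $\gamma_1(G)$ is NP-hard. However, for any $q\ge k\ge1$, a polynomial-time algorithm finds a stable $\widehat G$ of order at most $q$ with*
$$\|G-\widehat G\|_\infty\le\Big(1+\frac{Ck}{\sqrt{q(q-k+1)}}\Big)\gamma_k(G).$$
*Furthermore, $\gamma_{2k}(G)\le\frac Ck\sum_{i>k}\sigma_i(G)$. The constant $C$ is absolute.*

### C. Related Work

*1) Model reduction with guarantees:* balanced truncation [4] and Hankel-norm approximation [2] have error bounds of the type (1). Problem I.1 can be written as a rank-constrained linear matrix inequality [5], which is not convex. For scalar systems, Megretski's relaxation [6] achieves the ratio $k+1$; see also [7]. For matrix systems, the Hankel-norm approximant with the best constant term has ratio at most $4k+1$, as one sees by applying (1) to its difference from a near-optimal model. To our knowledge, no ratio $o(k)$ depending only on $k$ was known at order $k$, and no ratio $1+\varepsilon$ at order $O_\varepsilon(k)$, even for scalar systems. Other control design problems are known to be NP-hard [8], but we know of no such result for Problem I.1.

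*2) Low-rank Hankel optimization:* the identity between order and Hankel rank goes back to Kronecker and to Ho and Kalman. The nuclear norm was proposed as a heuristic for minimum-order approximation in [9], and was reweighted in [10]. Our objective is a form of the truncated nuclear norm [11].

*3) Rational approximation:* for scalar systems, our rounding theorem follows from [2] together with theorems of Peller [12] and Pekarskii [13]. Applying these entry by entry loses factors depending on $m$ and $p$. Our proof borrows four tools:

- the trace-class estimate of [12], [14];
- Pekarskii's use of Nehari's theorem to remove unstable poles [13];
- the pruning of multiscale expansions in the uniform norm [13], [15];
- the replacement of basis functions by nearby rational functions [16].

The new step is a matrix pruning argument that pays for each correction by its rank (Lemma VI.1).

### D. Outline

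Section II states the rounding theorem, and Section III introduces the algorithm. The main results are in Section IV, and their cost is discussed in Section V. Sections VI and VII contain the main proofs, and Section VIII concludes. The appendix contains the auxiliary estimates and the hardness reduction.

### E. Notation

We write $\|\cdot\|$ and $\|\cdot\|_*$ for the spectral and nuclear norms. A rational matrix function is *stable* if it has no pole in the closed unit disc. Systems have real coefficients. The order is the McMillan degree. It is subadditive, additive for summands with disjoint poles, and invariant under Möbius changes of variable. The relation $a\lesssim b$ means $a\le Cb$ for an absolute constant $C$.

## II. Reducing the Order of a System using Low-Rank Optimization

The block Hankel operator of a stable system is
$$\mathcal H(G):=(G_{s+t+1})_{s,t\ge0}.$$
Its singular values are the $\sigma_i(G)$, and its rank is $\operatorname{ord}G$. It is a block of the multiplication operator of any bounded function with the same positive Fourier coefficients. Hence
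$$\sigma_1(G)\le\|G(z)-X(1/z)\|_\infty\quad\text{for every stable }X.\tag{2}$$

Problem I.1 thus asks for a Hankel matrix of low rank in a convex set. A convex surrogate can only be expected to return a matrix of approximately low rank. The following theorem shows that this suffices.

**Theorem II.1** (Rounding). *There is an absolute constant $C_0$ such that, for every stable $G$ and all integers $0\le r\le q$,*
$$\gamma_q(G)\le\frac{C_0}{q-r+1}\sum_{i>r}\sigma_i(G).\tag{3}$$

The proof is given in Section VI. The factor $1/(q-r+1)$ is optimal: $G=z^{q+1}$ has $q+1$ singular values equal to one, and $\gamma_q(G)=1$.

## III. Our Approach: Reweighting and Rounding

We assume $1\le k\le q<\operatorname{ord}G$, since otherwise we can return $G$ itself. Put
$$\Lambda:=2\sqrt{\frac q{q-k+1}},\qquad \kappa:=\frac k{\sqrt{q(q-k+1)}}.$$
Then $2\le\Lambda\le2\sqrt n$ and $\kappa\ge1/n$.

**Definition III.1.** For $\gamma\ge\sigma_{k+1}(G)$, let $r\le k$ be the number of singular values of $\mathcal H(G)$ exceeding $\Lambda\gamma$. Let $\Pi$ and $\Pi'$ project onto the corresponding left and right singular spaces. The *weighted objective* of a stable error system $E$ is
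$$J(E):=\|(I-\Pi)\,\mathcal H(G-E)\,(I-\Pi')\|_*.$$

This convex function puts weight zero on the tangent space at the rank-$r$ truncation of $\mathcal H(G)$, and weight one on its complement.

We minimize $J$ over a finite-dimensional space. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\mathbf A$. Let $a_1,\dots,a_N$ list these eigenvalues, the point $0$, and the points
$$(1-2^{-\ell})\lambda_i/|\lambda_i|,\qquad \lambda_i\ne0,\quad 1\le\ell\le\lceil\log_2T\rceil.$$
Let $\mathcal V_M$ consist of the real $p\times m$ matrix functions $P(z)/\prod_i(1-a_iz)^M$, where $P$ is a polynomial of degree less than $MN$.

**Algorithm 1.** For each $\gamma=(1+1/n)^i\sigma_{k+1}(G)\le4n\sigma_{k+1}(G)$, $i\ge0$:

1. **Compute weights.** Determine $r$, $\Pi$ and $\Pi'$.
2. **Solve the convex problem.** Find $\widehat E$ minimizing $J$ over $\{E\in\mathcal V_M:\|E\|_\infty\le\gamma\}$, up to an additive error $\gamma/\Lambda$.
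3. **Round.** Reduce $G-\widehat E$ to order $q$ by Proposition V.1, with this $r$ and with $\eta=\gamma/n$.

Return the candidate closest to $G$, evaluating distances within a factor $1+1/n$.

*a) Choice of the threshold $\Lambda$:* a large threshold leaves more singular values to be penalized. A small one makes the tangent space a poor model of the low-rank manifold. Our choice balances the two effects.

*b) Choice of $M$:* we take the value from Lemma VII.2 with $\varepsilon=1/(2n+2)$. It is polynomial in $n$, $m$ and $\log T$.

## IV. Main Results

### A. Approximation Guarantee

**Theorem IV.1.** *There is an absolute constant $C$ such that Algorithm 1 returns a stable $\widehat G$ with $\operatorname{ord}\widehat G\le q$ and*
$$\|G-\widehat G\|_\infty\le(1+C\kappa)\,\gamma_k(G).$$
*Its cost, in the sense of Section V, is polynomial in $n$, $m$, $p$, $\log T$ and $\log(\sigma_1(G)/\sigma_{k+1}(G))$.*

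### B. Hardness of the Exact Problem

**Theorem IV.2.** *For some absolute $c>0$, it is NP-hard to distinguish $\gamma_1(G)\ge1$ from $\gamma_1(G)\le1-cm^{-5}$, where $G$ is an $m\times m$ matrix polynomial with rational coefficients.*

The proof is in Appendix D. Unless P = NP, the ratio $1+\varepsilon$ therefore cannot be reached at order exactly $k$ in time polynomial in the input size and $1/\varepsilon$.

### C. Examples and Discussion

*a) Order versus accuracy:* Theorem IV.1 contains three regimes.

| Order $q$ | Ratio to $\gamma_k(G)$ |
|---|---|
| $k$ | $O(\sqrt k)$ |
| $\lceil(1+\delta)k\rceil$, $0<\delta\le1$ | $O(\delta^{-1/2})$ |
| $O(k/\varepsilon)$, $0<\varepsilon\le1$ | $1+\varepsilon$ |

*b) Polynomial decay:* suppose $\sigma_i(G)\le i^{-\alpha}$ with $\alpha>1$. Then (1) gives $\gamma_q(G)=O_\alpha(q^{1-\alpha})$. Taking $r=\lfloor q/2\rfloor$ in (3) gives $O_\alpha(q^{-\alpha})$, for any number of inputs and outputs. By the lower bound in (1), this rate is the best possible.

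## V. Computational Considerations

We count real arithmetic operations and comparisons. Standard matrix decompositions are treated as primitives of polynomial cost, and we do not analyze floating-point errors. In this model, Theorem II.1 is constructive; see Appendix E.

**Proposition V.1.** *Let $G$ be given by a realization with $n$ states and spectral radius at most $1-1/T$. For $r\le q$ and $\eta>0$, one can compute a stable system of order at most $q$ whose error is at most the right side of (3) plus $\eta$. The cost is polynomial in $n,m,p,q,\log T$ and $\log(2+\sigma_1(G)/\eta)$.*

Step 3 applies this to a system of polynomial order with spectral radius at most $1-1/(2T)$.

In Step 2, the space $\mathcal V_M$ has dimension $mpMN$ and is invariant under the backward shift. In an orthonormal basis of the kind given in Appendix A, all Hankel operators involved are therefore finite matrices. In these coordinates, the feasible set lies between Euclidean balls of radii $\gamma/\sqrt{4MNT}$ and $\gamma\sqrt m$, and $J/\gamma$ is polynomially bounded on it. The norm constraint has a separation oracle based on an eigenvalue test [17]. The ellipsoid method [18] thus solves Step 2 at polynomial cost.

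There are $O(n\log n)$ values of $\gamma$, which gives the cost stated in Theorem IV.1.

## VI. Proof of the Rounding Theorem

We work on the real line. Let $\phi(y)=\max(1-|y|,0)$. A *node of level $\ell\in\mathbb Z$* is a pair $\nu=(\ell,x)$ with $x\in2^{-\ell}\mathbb Z$, and we set $\phi_\nu(y)=\phi(2^\ell(y-x))$. A *hat sum* is a finite expansion $\sum_\nu M_\nu\phi_\nu$ with complex matrix coefficients. Its *mass* is $\sum_\nu\|M_\nu\|_*$, and its *size* is $\sum_\nu\operatorname{rank}M_\nu$.

**Lemma VI.1** (Matrix pruning). *For a hat sum $f$ of mass at most $\mu$ and any $\tau>0$, there is a hat sum $S$ of size at most $12\mu/\tau$ and mass at most $74\mu$ such that $\|f-S\|_\infty\le3\tau$.*

*Proof.* Replace each coefficient $M$ by $\begin{pmatrix}0&M\\M^*&0\end{pmatrix}$, and take the upper right block at the end. We may then assume that the coefficients are Hermitian, with mass at most $2\mu$. Let their levels lie in $(\ell_0,\ell_1]$.

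*Fine to coarse.* A dyadic interval $Q=[x,x+2^{-\ell})$ of level $\ell$ has two children $Q^-,Q^+$. It *owns* the two nodes of level $\ell+1$ that it contains. Set $P_Q=0$ at level $\ell_1$. At levels $\ell_1-1,\dots,\ell_0$, decompose
$$P_{Q^-}+P_{Q^+}+\sum_{\nu\text{ owned by }Q}|M_\nu|=P_Q+R_Q\tag{4}$$
spectrally, where $|M|=(M^2)^{1/2}$. Here $P_Q$ carries the eigenvalues in $[0,\tau]$, and $R_Q$ those above $\tau$. Summing the traces in (4) gives
$$\sum_Q\operatorname{rank}R_Q\le2\mu/\tau.$$
For a node $\nu$ between two intervals $Q,Q'$ of its own level, put $\Gamma_\nu=3\tau I-P_Q-P_{Q'}$. Then $\tau I\preceq\Gamma_\nu\preceq3\tau I$.

*Coarse to fine.* We choose the coefficients $N_\nu$ of $S$ level by level. Let $e_\ell$ be the sum of $(M_\nu-N_\nu)\phi_\nu$ over all nodes of level at most $\ell$. It is affine on each interval of level $\ell$. We maintain
$$\pm e_\ell(x)\preceq\Gamma_{(\ell,x)}\qquad(x\in2^{-\ell}\mathbb Z),\tag{5}$$
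which holds for $e_{\ell_0}=0$.

Let $\nu=(\ell+1,x)$. Let $\mathcal Q_\nu$ consist of the one or two intervals of level $\ell$ whose closure contains $x$. Then
$$\pm e_\ell(x)\preceq3\tau I-\sum_{Q\in\mathcal Q_\nu}P_Q.$$
If $x$ is an endpoint, this is (5). If $x$ is a midpoint, it follows by averaging (5) over the two endpoints.

The two intervals of level $\ell+1$ adjacent to $x$ are children of members of $\mathcal Q_\nu$, and one member owns $\nu$. By (4),
$$(3\tau I-\Gamma_\nu)+|M_\nu|\preceq\sum_{Q\in\mathcal Q_\nu}(P_Q+R_Q).$$
Hence $X=e_\ell(x)+M_\nu$ satisfies
$$\pm X\preceq\Gamma_\nu+\sum_{Q\in\mathcal Q_\nu}R_Q.$$
It follows that $\Gamma_\nu^{-1/2}X\Gamma_\nu^{-1/2}$ has at most $2\sum_{Q\in\mathcal Q_\nu}\operatorname{rank}R_Q$ eigenvalues outside $[-1,1]$. Let $Y$ be its spectral part for those eigenvalues, and set $N_\nu=\Gamma_\nu^{1/2}Y\Gamma_\nu^{1/2}$. Then $e_{\ell+1}(x)=X-N_\nu$ satisfies (5).

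At level $\ell_1$, (5) gives $\|f-S\|_\infty\le3\tau$. Each $Q$ belongs to three sets $\mathcal Q_\nu$, so the size is at most $12\mu/\tau$. Finally, $\|N_\nu-M_\nu\|=\|e_\ell(x)-e_{\ell+1}(x)\|\le6\tau$. Weyl's inequality gives $\|N_\nu\|_*\le\|M_\nu\|_*+6\tau\operatorname{rank}N_\nu$, so the mass is at most $2\mu+72\mu$. ∎

The next two lemmas pass between rational functions and hat sums. They are proved in Appendices A and B.

**Lemma VI.2.** *Let $F$ be stable of order at most $n$, with $\|\mathcal H(F)\|_*\le s$. Put $\Phi(x)=F\big(\frac{x-\mathrm i}{x+\mathrm i}\big)-F(1)$. For every integer $j\ge1$ there is a hat sum $f$ with $O(n^3j^2)$ terms and mass $\lesssim s$ such that $\|\Phi-f\|_\infty\lesssim s/j$.*

**Lemma VI.3.** *There is a scalar rational function $\psi$, bounded on $\mathbb R$, with the following property. For every integer $j\ge1$, the function $\phi-\psi$ is uniformly within $1/j$ of a hat sum of mass at most $1/296$. This sum has $O(j^2)$ terms, with levels between $0$ and $O(\log 2j)$.*

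We also use Glover's all-pass construction [2, Sections 6, 7 and 9], transferred to the disc. The rectangular case follows by padding with zeros.

**Theorem VI.1** (Glover). *For a stable $G$ and $r\ge0$, there are stable systems $G^{(r)}$ and $F$, computable from a balanced realization, such that $\operatorname{ord}G^{(r)}\le r$ and*
$$\|G(z)-G^{(r)}(z)-F(1/z)\|_\infty\le\sigma_{r+1}(G),\qquad\sigma_i(F)\le\sigma_{r+i}(G)\quad(i\ge1).$$

*Proof of Theorem II.1.* Let $s=\sum_{i>r}\sigma_i(G)$, which we may assume positive. Apply Theorem VI.1 with $r'=r+\lfloor(q-r)/2\rfloor$. Then
$$\sigma_{r'+1}(G)\le\frac{2s}{q-r+1},\qquad\|\mathcal H(F)\|_*\le s.$$

*Step 1: approximating $F$.* Fix $j\ge1$. Let $f_0$ be the hat sum of Lemma VI.2, with mass at most $\mu\lesssim s$. Given $f_t$ of mass at most $4^{-t}\mu$, apply Lemma VI.1 with $\tau=2^{-t}\mu/j$. The resulting $S_t=\sum_\nu N_\nu\phi_\nu$ has size at most $12\cdot2^{-t}j$ and mass at most $74\cdot4^{-t}\mu$.

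Let $\psi_\nu$ be the corresponding shifted dilates of $\psi$, and put $\Psi_t=\sum_\nu N_\nu\psi_\nu$. Its order is at most $\operatorname{ord}\psi$ times the size of $S_t$. These changes of variable map hats of nonnegative level to hats. By Lemma VI.3, $S_t-\Psi_t$ is therefore uniformly within $74\cdot4^{-t}\mu/j$ of a hat sum $f_{t+1}$ of mass at most $4^{-t-1}\mu$.

Once $2^t>12j$, we have $S_t=0$ and stop. Summing the geometric series,
$$\operatorname{ord}\sum_t\Psi_t\le24j\operatorname{ord}\psi,\qquad\Big\|\Phi-\sum_t\Psi_t\Big\|_\infty\lesssim s/j.$$
Return to the circle, add $F(1)$, and replace $z$ by $1/z$. Averaging with the function that has conjugated coefficients makes the result real. With $C_1=48\operatorname{ord}\psi$, we obtain a real rational $R$ such that
$$\operatorname{ord}R\le C_1j,\qquad\|F(1/z)-R(z)\|_\infty\lesssim s/(j+1).$$
This also holds for $j=0$ with $R=F(1)$, because Lemma VI.2 implies $\|\Phi\|_\infty\lesssim s$. Choosing $j=\lfloor(q-r')/C_1\rfloor$ gives
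$$\theta:=\|G-G^{(r')}-R\|_\infty\lesssim\frac s{q-r+1}.$$

*Step 2: restoring stability.* Write $R(z)=R_+(z)+R_-(1/z)$ with $R_\pm$ stable. By (2), $\sigma_1(R_-)\le\theta$. Theorem VI.1 with $r=0$, applied to $R_-$, gives a stable $X$ with
$$\operatorname{ord}X\le\operatorname{ord}R_-,\qquad\|R_-(1/z)-X(z)\|_\infty\le\theta.$$
The stable system $G^{(r')}+R_++X$ has order at most $r'+C_1j\le q$ and error at most $2\theta$. ∎

## VII. Proof of Theorem IV.1

We first show that the weighted objective controls the tail of the singular values, and that it is small at every good model of order $k$.

**Lemma VII.1.** *Let $E$ be stable with $\|E\|_\infty\le\gamma$. Then*
$$\sum_{i>r}\sigma_i(G-E)\le J(E)+2r\gamma/\Lambda.$$
*If moreover $\operatorname{ord}(G-E)\le k$, then $J(E)\le2(k-r)\Lambda\gamma+2r\gamma/\Lambda$.*

*Proof.* Split $\mathcal H(G-E)$ into blocks $X_{11},X_{12},X_{21},X_{22}$ according to $\Pi$ and $\Pi'$, so that $J(E)=\|X_{22}\|_*$. The operator $\mathcal H(G)$ is block diagonal, and $\|\mathcal H(E)\|\le\gamma$. Hence
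$$\|X_{12}\|,\|X_{21}\|\le\gamma,\qquad\sigma_{\min}(X_{11})\ge\Lambda\gamma/2,\qquad\|X_{22}\|\le(\Lambda+1)\gamma.$$
Let $Z=X_{21}X_{11}^{-1}X_{12}$, with $Z=0$ if $r=0$. It has rank at most $r$ and norm at most $2\gamma/\Lambda$.

Replacing $X_{22}$ by $Z$ gives an operator of rank $r$. The tail is therefore at most $\|X_{22}-Z\|_*$, which proves the first claim. In the second case, the Schur complement $X_{22}-Z$ has rank at most $k-r$ and norm at most $(\Lambda+2)\gamma\le2\Lambda\gamma$. The triangle inequality finishes the proof. ∎

The next lemma, proved in Appendix C, shows that little is lost by searching in $\mathcal V_M$.

**Lemma VII.2.** *For $0<\varepsilon<1$ there is $M$, polynomial in $n,m,\log T$ and $1/\varepsilon$, with the following property. For every stable $E^\circ$ with $\operatorname{ord}E^\circ\le2n$ and $\|E^\circ\|_\infty\le\gamma$, some $E\in\mathcal V_M$ satisfies*
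$$\|E\|_\infty\le\|E^\circ\|_\infty+\varepsilon\gamma,\qquad J(E)\le J(E^\circ)+\varepsilon\gamma.$$

*Proof of Theorem IV.1.* By (1), one of the tested values satisfies
$$(1+1/n)\gamma_k(G)\le\gamma\le(1+1/n)^2\gamma_k(G).$$
Let $\varepsilon=1/(2n+2)\le1/\Lambda$. There is a stable $G^\circ$ of order at most $k$ with $\|G-G^\circ\|_\infty\le(1-\varepsilon)\gamma$. Lemma VII.2, applied to $E^\circ=G-G^\circ$, gives a feasible point for Step 2. Thus $J(\widehat E)\le J(E^\circ)+2\gamma/\Lambda$. Both parts of Lemma VII.1 now yield
$$\sum_{i>r}\sigma_i(G-\widehat E)\le2(k-r)\Lambda\gamma+6k\gamma/\Lambda.$$
Since $(k-r)/(q-r+1)\le k/q$ and $r\le k$,
$$\frac1{q-r+1}\sum_{i>r}\sigma_i(G-\widehat E)\le\frac{2k\Lambda\gamma}q+\frac{6k\gamma}{\Lambda(q-k+1)}=7\kappa\gamma.$$
The candidate from Step 3 therefore has error at most $(1+7C_0\kappa+1/n)\gamma$. As $1/n\le\kappa$, the claim follows. ∎

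## VIII. Conclusion & Outlook

Optimal $H_\infty$ model reduction is NP-hard, but its optimum can be approached within any fixed factor larger than one at the price of a constant factor in the order. We do not know whether a constant ratio is attainable at order exactly $k$, or whether the exact problem remains hard for scalar systems. Our constants are large and we have not tested the method numerically, so a practical rounding procedure remains to be designed.

## Appendix

### A. Proof of Lemma VI.2

*A derivative bound.* Let $F$ have a realization with eigenvalues $\lambda_1,\dots,\lambda_n$. We identify $\mathcal H(F)$ with the kernel
$$\frac{F(z)-F(w)}{z-w}=\sum_{s,t\ge0}F_{s+t+1}z^sw^t=\mathbf C(I-z\mathbf A)^{-1}(I-w\mathbf A)^{-1}\mathbf B.\tag{6}$$
In each variable, its entries lie in the subspace $\mathcal K$ of the Hardy space $H^2$ with the orthonormal Takenaka–Malmquist basis
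$$\chi_i(z)=\frac{\sqrt{1-|\lambda_i|^2}}{1-\lambda_iz}\prod_{l<i}\frac{z-\bar\lambda_l}{1-\lambda_lz},\qquad1\le i\le n.$$
The coefficient matrix of (6) in this basis has norm $\sigma_1(F)$. Setting $w=z$ gives
$$\|F'(z)\|\le\sigma_1(F)\sum_i\frac{1-|\lambda_i|^2}{|1-\lambda_iz|^2}\qquad(|z|\le1).\tag{7}$$
Put $b_i=\alpha_i-\mathrm i\beta_i=-\mathrm i(1+\lambda_i)/(1-\lambda_i)$, so that $\beta_i>0$. In the upper half-plane, (7) becomes
$$\|\Phi'(a)\|\le s\sum_i\frac{2\beta_i}{|a-b_i|^2}.\tag{8}$$

*A trace-class bound* (cf. [12], [14]). Write $\Phi(a)=\int_0^\infty g(t)e^{\mathrm iat}\,dt$. The bilinear transform preserves Hankel singular values [2]. Hence $g(t+t')=\sum_i\sigma_i(F)u_i(t)v_i(t')^{\top}$, with $u_i,v_i$ of unit $L^2$ norm. For $\widetilde u(a)=\int_0^\infty t^{1/2}u(t)e^{\mathrm iat}\,dt$, Plancherel's theorem gives
$$\iint_{\operatorname{Im}a>0}\|\widetilde u(a)\|^2=\pi\|u\|_{L^2}^2.$$
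Since $\int_0^t\sqrt{t'(t-t')}\,dt'=\pi t^2/8$, we have $-\frac\pi8\Phi''=\sum_i\sigma_i(F)\widetilde u_i\widetilde v_i^{\top}$. By the Cauchy–Schwarz inequality,
$$\iint_{\operatorname{Im}a>0}\|\Phi''(a)\|_*\le8s.\tag{9}$$

*The expansion.* For $h=2^{-\ell}$, define
$$\Phi_\ell=\sum_{x\in h\mathbb Z}\big[\Phi(x+\mathrm ih)-\mathrm ih\,\Phi'(x+\mathrm ih)\big]\phi_{(\ell,x)}.$$
Uniformly on $\mathbb R$, $\Phi_\ell\to\Phi$ as $\ell\to\infty$, and $\Phi_\ell\to0$ as $\ell\to-\infty$. Thus $\Phi=\sum_\nu M_\nu\phi_\nu$, where $M_{(\ell,x)}=\Phi_\ell(x)-\Phi_{\ell-1}(x)$.

This coefficient is a linear function of the values of $\Phi$ and $h\Phi'$ in the box $\Omega_\nu=[x-h,x+h]\times[h,2h]$. It vanishes for affine $\Phi$. By Taylor's formula,
$$\|M_\nu\|_*\lesssim h^2\max_{\Omega_\nu}\|\Phi''\|_*,\qquad\|M_\nu\|\lesssim h\max_{\Omega_\nu}\|\Phi'\|.$$
By the mean value property, the first bound is at most a constant times the integral of $\|\Phi''\|_*$ over the $h/2$-neighborhood of $\Omega_\nu$. These neighborhoods have bounded overlap, so (9) gives $\sum_\nu\|M_\nu\|_*\lesssim s$.

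*Truncation.* Let $K=nj$. Keep $(\ell,x)$ if, for some $i$,
$$\beta_i/K\le h\le K\beta_i\quad\text{and}\quad|x-\alpha_i|\le2K\beta_i.$$
This keeps $O(nK^2)$ nodes. For any other node, any $i$ and any $a\in\Omega_\nu$,
$$\frac{h\beta_i}{|a-b_i|^2}\le\begin{cases}h/\beta_i,&h<\beta_i/K,\\ \beta_i/h,&h>K\beta_i,\\ h/(K^2\beta_i),&\text{otherwise.}\end{cases}$$
These bounds sum over the levels to at most $6/K$. The hats of each level sum to one. By (8), the discarded terms therefore have uniform norm $\lesssim ns/K=s/j$. ∎

### B. Proof of Lemma VI.3

Let $P_y(x)=y/(\pi(x^2+y^2))$. Then $\operatorname{Var}((P_y*\phi)')\le\operatorname{Var}(\phi')=4$, and $\sup_x(1+x^2)|P_y*\phi-\phi|\to0$ as $y\to0$. For fixed $y$, the Riemann sums of this convolution are rational. They converge to it, together with their second derivatives, in the same weighted norm.

So for every $\epsilon>0$ there is a rational $\psi$ such that $g=\phi-\psi$ satisfies
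$$|g(x)|\le\epsilon/(1+x^2),\qquad\operatorname{Var}(g')\le9.$$
Let $g_\ell=\sum_xg(x)\phi_{(\ell,x)}$. The coefficient of $g_{\ell+1}-g_\ell$ at the midpoint of an interval of level $\ell$ is at most $2^{-\ell}/4$ times the variation of $g'$ there. Its other coefficients vanish. Hence the expansion $g=g_\ell+\sum_{l\ge\ell}(g_{l+1}-g_l)$ has mass at most
$$\sum_{x\in2^{-\ell}\mathbb Z}\frac\epsilon{1+x^2}+\frac92\,2^{-\ell}.$$
Fix $\ell\ge0$, and then $\epsilon$, so that this is at most $1/296$.

Now discard the terms of level above $L$ and those with $|x|>2^L$. Since $g(x)=O(x^{-2})$ and $g''(x)=O(x^{-4})$ at infinity, the discarded mass is $O(2^{-L})$. Take $L=\log_2j+O(1)$. ∎

### C. Proof of Lemma VII.2

We smooth $E^\circ$ by composing it with a self-map of the disc adapted to the poles of $G$, and then project onto $\mathcal V_M$.

*The self-map.* Define
$$d(z)=\min_i|1-a_iz|,\qquad \xi(z)=\sum_i\frac1{1-a_iz}.$$
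The function $d$ is 1-Lipschitz, and $1/(2T)\le d\le1$ on the closed disc. For each $|z|\le1$, some listed point $a$ satisfies
$$1-|a|\ge d(z)/2,\qquad|1-az|\le2d(z).\tag{10}$$
If $d(z)=1$, take $a=0$. Otherwise, let $a_i$ attain the minimum, so that $1-|a_i|\le d(z)$. Take $a=(1-2^{-\ell})a_i/|a_i|$ with $d(z)/2<2^{-\ell}\le d(z)$. Then $|a-a_i|\le d(z)$, which gives (10).

Every term of $\xi$ has positive real part, and one term equals $1$. With (10), we get on the closed disc
$$\max\{1,1/(8d)\}\le\operatorname{Re}\xi\le|\xi|\le N/d.$$
Let $\eta=\varepsilon/(2100N^3)$ and $\varphi(z)=z(1-\eta/\xi(z))$. This function has real coefficients and fixes $0$. From $|1-\eta/\xi|^2\le1-\eta\operatorname{Re}\xi/|\xi|^2$ we obtain
$$|\varphi(z)|\le1-\frac{\eta d(z)}{16N^2},\qquad|\varphi(z)-z|\le8\eta d(z).\tag{11}$$
By Littlewood's subordination theorem, $\mathcal Cu=u\circ\varphi$ is a contraction on $H^2$. Put $f=E^\circ\circ\varphi$. Then $\|f\|_\infty\le\|E^\circ\|_\infty$.

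*The objective at $f$.* With $g_i=1/((1-a_iz)\xi)$, we have $|g_i|\le8$ and
$$\frac{\varphi(z)-\varphi(w)}{z-w}=1-\eta\sum_i(1-a_iz-a_iw)g_i(z)g_i(w).$$
The kernel (6) of $f$ is this expression times the kernel of $\mathcal C\mathcal H(E^\circ)\mathcal C^\top$. Multiplying a kernel by $u(z)v(w)$, with $u,v$ bounded and analytic, increases its nuclear norm by at most the factor $\|u\|_\infty\|v\|_\infty$. Since $\|\mathcal H(E^\circ)\|_*\le2n\gamma$,
$$\|\mathcal H(f)-\mathcal C\mathcal H(E^\circ)\mathcal C^\top\|_*\le384Nn\eta\gamma.$$

Let $\mathcal K$ and $\chi_i$ be as in Appendix A, for the system $G$. Put $k_i(z)=\sqrt{1-|\lambda_i|^2}/|1-\lambda_iz|$. Differentiation gives $|\chi_i'|\le2nk_i/d$. On the segment from $z$ to $\varphi(z)$, (11) shows that $d\ge d(z)/2$ and $k_i\le2k_i(z)$. Hence $|\chi_i\circ\varphi-\chi_i|\le64n\eta k_i$. So $\mathcal C-I$ has norm at most $\theta=64n^{3/2}\eta$ on $\mathcal K$.

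The singular vectors of $\mathcal H(G)$ have entries in $\mathcal K$. In particular, $\|(I-\Pi)\mathcal C\Pi\|\le\theta$, and likewise for $\Pi'$. Write $\mathcal P(X)=(I-\Pi)X(I-\Pi')$ and $H_0=\mathcal P(\mathcal H(G))$, so that $\|H_0\|_*\le n\Lambda\gamma$. Then
$$\|H_0-\mathcal P(\mathcal CH_0\mathcal C^\top)\|_*\le2\theta n\Lambda\gamma,$$
$$\big\|\mathcal P\big(\mathcal C[\mathcal H(E^\circ)-\mathcal P(\mathcal H(E^\circ))]\mathcal C^\top\big)\big\|_*\le4\theta n\gamma.$$
The map $X\mapsto\mathcal P(\mathcal CX\mathcal C^\top)$ does not increase the nuclear norm, and $J(E^\circ)=\|H_0-\mathcal P(\mathcal H(E^\circ))\|_*$. Adding the three errors,
$$J(f)\le J(E^\circ)+896N^3\eta\gamma\le J(E^\circ)+\varepsilon\gamma/2.$$

*Projection.* Let $\delta=\eta/(32N^2)$, $|z|=1$, $d=d(z)$ and $|\zeta-z|\le\delta d$. Then $|1-a_i\zeta|\ge d/2$ for all $i$, and successively
$$|\xi'(\zeta)|\le4N/d^2,\qquad|\xi(\zeta)|\ge1/(16d),\qquad|\varphi'(\zeta)|\le1+2064N\eta\le2.$$
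By (11), $|\varphi(\zeta)|\le1$. Thus $f$ is analytic and bounded by $\gamma$ on and inside the curve $\mathcal L=\{(1+\delta d(z))z:|z|=1\}$. This curve has length $O(1)$ and distance at least $\delta/(2T)$ from the disc.

Let $\Theta=\prod_i(z-\bar a_i)/(1-a_iz)$. On $\mathcal L$, each factor has modulus at least one. The factor from (10) gives
$$|\Theta(\zeta)|^2\ge1+\frac{(1-|a|^2)(|\zeta|^2-1)}{|1-a\zeta|^2}\ge1+\delta/9.$$
Let $E\in\mathcal V_M$ be the entrywise projection of $f$ onto $H^2\ominus\Theta^MH^2$. Cauchy's formula gives
$$(f-E)(z)=\frac{\Theta(z)^M}{2\pi\mathrm i}\int_{\mathcal L}\frac{f(\zeta)\,d\zeta}{\Theta(\zeta)^M(\zeta-z)}.$$
On the closed disc, $g=f-E$ and its first three derivatives are therefore bounded by $\gamma(MNT/\delta)^{O(1)}(1+\delta/9)^{-M/2}$. Moreover, in terms of Taylor coefficients,
$$\|\mathcal H(g)\|_*\le\sum_tt\|g_t\|_*\lesssim m(\|g\|_\infty+\|g'''\|_\infty).$$
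Taking $M=O(\delta^{-1}\log(mT/\delta))$ makes both $\|g\|_\infty$ and $\|\mathcal H(g)\|_*$ at most $\varepsilon\gamma/2$. ∎

### D. Proof of Theorem IV.2

Take a 3-SAT formula with $m-1$ variables, and let $e_0,\dots,e_{m-1}$ be the standard basis of $\mathbb R^m$. Form the following pairs of vectors:

- $(e_0,e_0)$;
- $(e_i,\,e_i+\frac34e_0)$ and $(e_i,\,e_i-\frac34e_0)$ for each variable $i$;
- $(e_0,\,2e_0+s_1e_{i_1}+s_2e_{i_2}+s_3e_{i_3})$ for each clause with variables $i_l$ and signs $s_l$.

Normalize them to pairs of unit vectors $(x_j,y_j)$, $1\le j\le L$.

A satisfying assignment gives $v\in\{\pm1\}^m$ with $v_0=1$. The matrix $Z=vv^\top/m$ then has $x_j^\top Zy_j\ge\alpha:=1/(5m)$ for all $j$.

Conversely, suppose $(x_j^\top u)(y_j^\top v)>0$ for all $j$. By the first pair, we may rescale so that $u_0=v_0=1$. The variable pairs force $|v_i|>3/4$. The clause pairs then show that the signs of the $v_i$ satisfy the formula.

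Let $K=2L+1$, $\omega=e^{2\pi\mathrm i/K}$ and $D_j(w)=K^{-1}\sum_{t=0}^{K-1}(\omega^{-j}w)^t$. On the circle, $\sum_{|j|\le L}|D_j|^2=1$. Define the real matrix polynomials
$$g(w)=\sum_{j=1}^L\big(D_j(w)^3+D_{-j}(w)^3\big)x_jy_j^\top,\qquad G(z)=z\,g(z^2).$$
Then $g(\omega^j)=x_jy_j^\top$, and $\|g(w)\|\le\max_{j\ne0}|D_j(w)|\le1$ on the circle.

*If $\gamma_1(G)<1$, the formula is satisfiable.* Let $F=F_0+uv^\top z/(1-az)$, with $-1<a<1$, have error less than one. Taking odd parts gives
$$\|g(w)-uv^\top/(1-a^2w)\|<1\qquad(|w|=1).$$
Evaluate at $\omega^j$ and test against $x_j$ and $y_j$. Since $\operatorname{Re}(1-a^2w)^{-1}>0$, we get $(x_j^\top u)(y_j^\top v)>0$ for every $j$.

*If the formula is satisfiable, then $\gamma_1(G)\le1-c\alpha^5$.* Let $t=c_1\alpha^4$ for a small absolute $c_1>0$. We show that $\|g(w)-tZ\|\le1-t\alpha/2$ on the circle. This suffices, since $tzZ$ has order one.

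Fix $w$, and choose unit vectors $x,y$ with $x^*(g(w)-tZ)y=\|g(w)-tZ\|$. We may assume that this value is at least $1-t$. Then $\operatorname{Re}x^*g(w)y\ge1-2t$, so $|D_j(w)|\ge1-2t$ for some $j\ne0$.

Write $w=\omega^je^{\mathrm i\vartheta}$ with $|\vartheta|\le\pi$. The Dirichlet kernel satisfies
$$|D_j(w)|\le1-c_2\min(1,K^2\vartheta^2),\qquad|D_j(w)-1|\le K|\vartheta|$$
for an absolute $c_2>0$. Hence $|D_j(w)-1|\lesssim\sqrt t$, while $\sum_{l\ne j}|D_l(w)|^2\le4t$. With $X=x_{|j|}y_{|j|}^\top$, it follows that $\|g(w)-X\|\lesssim\sqrt t$.

Consequently $\operatorname{Re}x^*Xy\ge1-O(\sqrt t)$, which means $\|xy^*-X\|_F\lesssim t^{1/4}$. As $\|Z\|_F=1$, we get $\operatorname{Re}x^*Zy\ge\alpha/2$ when $c_1$ is small. This proves the claim.

Finally, $\gamma_1$ is homogeneous and 1-Lipschitz in $G$. Rounding the coefficients to inverse-polynomial accuracy and rescaling preserves a gap of order $m^{-5}$. ∎

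### E. Computational Details

*Proof of Proposition V.1.* We follow Section VI, after moving the poles of Glover's system $F$ away from the circle. We may assume $\sigma_1(G)>0$. Let
$$1-\rho=\min\{1/2,\ \eta/(2nT\sigma_1(G))\}.$$
By (7), $\|G(z)-G(\rho z)\|_\infty\le\eta$.

Convolve the error in Theorem VI.1 with the Poisson kernel of radius $\rho$. This replaces $G$, $G^{(r')}$ and $F$ by their dilates $G(\rho\,\cdot)$, $G^{(r')}(\rho\,\cdot)$ and $F(\rho\,\cdot)$. It increases neither the error nor any order or Hankel singular value. The points $b_i$ of Appendix A now satisfy $|b_i|\le2/(1-\rho)$ and $\beta_i\ge(1-\rho)/2$. The hat sum of Lemma VI.2 thus has polynomially many terms, with levels of magnitude $O(\log(2nq/(1-\rho)))$. Its nodes can be found by bisection.

In Lemma VI.1, only the owners of nonzero coefficients and their ancestors have a nonzero left side in (4). Corrections occur only at nodes in the closures of these intervals, where $e_\ell$ can be evaluated directly. Pruning therefore has polynomial cost.

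There are $O(\log2q)$ rounds. Each produces $O(q^3)$ terms and adds $O(\log2q)$ levels. The remaining steps are a splitting into stable and antistable parts and one further use of Theorem VI.1. ∎
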